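\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}
\def\Om{\Omega}
\def\pa{\partial}
\def\na{\nabla}
\def\De{\Delta}
\def\la{\lambda}
\def\ep{\epsilon}
\def\al{\alpha}
\def\de{\delta}
\def\si{\sigma}
\def\E{\mathcal E}

\begin{document}

\title[The Br\'ezis--Nirenberg heat flow]{A priori bounds for global solutions of the Br\'ezis--Nirenberg heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\ge3$, $p=(N+2)/(N-2)$, $\la>0$, and let $\Om$ be a smooth bounded domain in $\R^N$. We consider the problem
\[
\begin{cases}
u_t=\De u+\la u+|u|^{p-1}u, & \text{in }\Om\times(0,T),\\
u=0, & \text{on }\pa\Om\times(0,T).
\end{cases}
\]
By means of a local Pohozaev identity, we prove that if $N\ge7$, then every global solution is bounded, by a constant which depends on the solution only through the supremum of its initial value. In particular, there is no infinite time blow-up. Nothing is assumed on the sign, the symmetry or the energy of the solution, or on the shape of $\Om$. We also show that the estimate fails in each of the dimensions $3\le N\le6$.
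\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $N\ge3$, $p=(N+2)/(N-2)$, $2^*=p+1$, $\la>0$, and let $\Om$ be a smooth bounded domain in $\R^N$. This paper concerns the parabolic problem
\begin{equation}\label{P}
\begin{cases}
u_t=\De u+\la u+|u|^{p-1}u, & \text{in }\Om\times(0,T),\\
u=0, & \text{on }\pa\Om\times(0,T),\\
u(\cdot,0)=u_0\in L^\infty(\Om).
\end{cases}
\end{equation}
Here $T\le\infty$ is the maximal existence time of the classical solution, which is called global if $T=\infty$. Problem \eqref{P} is the $L^2$ gradient flow of the functional
\[
E(u)=\frac12\int_\Om\big(|\na u|^2-\la u^2\big)dx-\frac1{2^*}\int_\Om|u|^{2^*}dx,
\]
and its equilibria are the solutions of the Br\'ezis--Nirenberg problem \cite{BN}
\begin{equation}\label{BN}
-\De w=\la w+|w|^{p-1}w,\qquad w\in H^1_0(\Om).
\end{equation}

For subcritical exponents, global solutions are bounded, and the bound is uniform on bounded sets of initial values. This is the outcome of the works of Ni, Sacks and Tavantzis \cite{NST}, Cazenave and Lions \cite{CL}, Giga \cite{Gi} and Quittner \cite{Q}. See \cite{QS} for the many uses of this a priori estimate.

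For the critical exponent and $\la=0$, both statements are false. Unbounded global solutions were found in a ball by Galaktionov and V\'azquez \cite{GV}, and in general domains by Cort\'azar, del Pino and Musso \cite{CDM}. Sign-changing examples are given in \cite{DMWZ}. For the long time dynamics in $\R^N$, see \cite{Ar,CMR,KM}.

A positive $\la$ changes the elliptic theory. Devillanova and Solimini \cite[Theorem 1.1]{DS} proved that if $N\ge7$, then every set of solutions of \eqref{BN} which is bounded in $H_0^1(\Om)$ is bounded in $L^\infty(\Om)$. Since $E(w)=\frac1N\int_\Om|w|^{2^*}$ for solutions, this means that
\begin{equation}\label{DS}
\|w\|_\infty\le K(B)\quad\text{for every solution $w$ of \eqref{BN} with }E(w)\le B.
\end{equation}
Their method was carried over to the $p$-Laplacian by Cao, Peng and Yan \cite{CPY}, and to equations with two critical terms by Wang and Xiang \cite{WX}.

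This raises the question whether a positive $\la$ restores the a priori estimate for the flow as well. The bound \eqref{DS} does not answer it. A global solution only provides Palais--Smale sequences, and these need not be compact in any dimension. The closest result that we know is due to Jin and Xiong \cite{JX}, who excluded bubbling for nonnegative solutions of a different flow of $E$, the critical fast diffusion equation, when $N\ge4$ and $0<\la<\la_1(\Om)$. For nonnegative solutions the bubbles are explicit. For general solutions they are not classified and may be degenerate, so there is no family of profiles to modulate. To our knowledge, the question has remained open.

We start from the idea of \cite{DS,CPY,WX}. One writes a local Pohozaev identity whose boundary terms lie in a safe region, free of concentration. If the bubbles approach $\pa\Om$, one places the center of the identity outside $\Om$. For bubbles of size $\ell$, the linear term contributes $\la\ell^2$, and this dominates the flux $\ell^{(N-2)/2}$ when $N\ge7$. For the flow, the identity contains a further term, linear in $u_t$, which is not small. We write this term as the time derivative of a second moment of the energy, up to an error which is quadratic in $u_t$. The Pohozaev sign then says that a cluster of bubbles cannot contract. Our main result is as follows.

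\begin{thm}\label{T1}
Suppose that $N\ge7$ and $\la>0$. Let $u$ be a solution of \eqref{P} such that either $T=\infty$ or $\inf_{0<t<T}E(u(t))>-\infty$. Then $u$ is global and bounded. Moreover, every sequence $t_n\to\infty$ has a subsequence along which $u(t_n)$ converges in $C^1(\bar\Om)$ to a solution of \eqref{BN}.
\end{thm}

From Theorem \ref{T1} we derive the a priori estimate, in the optimal range of dimensions.

\begin{thm}\label{T2}
\textup{(i)} Suppose that $N\ge7$ and $\la>0$. For every $B>0$ there is $C=C(\Om,\la,B)$ such that every global solution of \eqref{P} with $\|u_0\|_\infty\le B$ satisfies
\[
\sup_{t>0}\|u(t)\|_\infty\le C.
\]
\textup{(ii)} This assertion is false if $3\le N\le6$, $\Om$ is a ball and $\la>0$ is small.
\end{thm}

We comment on the ingredients. The use of a second moment of the energy, and of a refined bound for the time derivative in the neck, is taken from Waldron's work on the Yang--Mills flow \cite{Wa}, where it rules out singularities in finite time. In infinite time the flux accumulates, and the size of a cluster no longer controls the gain from the linear term. We deal with this by subtracting a background solution. The flux is then compared directly with the $L^2$ norm of the remainder, on time intervals of any length (Proposition \ref{charge}).

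The new phenomenon in Theorem \ref{T1} is the case $T=\infty$. For $\la=0$ and $N\ge7$, finite time blow-up of Type II was excluded by Wang and Wei \cite{WW} for nonnegative solutions; see also the recent preprint \cite{TI}. The case $T<\infty$ of Theorem \ref{T1} is a counterpart of these works. We prove it because Theorem \ref{T2} requires it for $\la>0$ and up to the boundary. We also point out that Theorem \ref{T2}(ii) concerns the uniform estimate only. It does not say whether a single global solution can be unbounded when $N\le6$.

The plan of the paper is the following. Section 2 contains the integral estimates, and Section 3 the estimates on safe regions. The theorems are proved in Section 4. A monotonicity formula and its consequences are placed in Appendix A, and a global compactness result in Appendix B.

We write $B_r=B_r(0)$, $\nu$ for the outward unit normal, $\|\cdot\|_k$ for the $L^k$ norm in space, and $\fint$ for an average. Functions are extended by zero outside their domains. We put
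\[
m=\frac{N-2}2,\qquad f(s)=\la s+|s|^{p-1}s,\qquad F(s)=\int_0^sf,\qquad e(u)=\frac{|\na u|^2}2-\frac{|u|^{2^*}}{2^*}.
\]
Thus $p=1+2/m$ and $2^*=N/m$. If $N\ge7$, then $m\ge5/2$ and $p<2$. Until the proof of Theorem \ref{T2}, the constants $C,c>0$ may depend on $\Om$, $\la$ and the solution $u$.

\section{Integral estimates}

In Sections 2 and 3 and in the appendices, $N\ge7$ and $u$ is as in Theorem \ref{T1}. After a shift in time, $u$ is a classical solution up to $t=0$. Put $\tau_0=\frac14\min\{1,T\}$. For a smooth vector field $X$, we have the Pohozaev identity
\begin{equation}\label{Poh}
\begin{aligned}
-\int_\Om u_t\,X\cdot\na u={}&\int_\Om\Big(\pa_iX_j\,\pa_iu\,\pa_ju-\big(\tfrac12|\na u|^2-F(u)\big)\operatorname{div}X\Big)\\
&-\frac12\int_{\pa\Om}X\cdot\nu\,|\pa_\nu u|^2 .
\end{aligned}
\end{equation}

\begin{lem}\label{energy}
We have $\int_0^T\|u_t\|_2^2dt<\infty$, $\sup_t\|u\|_2<\infty$, and
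\begin{equation}\label{H1}
\|\na u\|_2^2+\|u\|_{2^*}^{2^*}\le C(1+\|u_t\|_2),\qquad \int_{\pa\Om}|\pa_\nu u|^2\le C\big(1+\|u_t\|_2^{3/2}\big).
\end{equation}
For every $N\ge3$, global solutions satisfy $E(u(t))\ge0$.
\end{lem}

\begin{proof}
We have $\frac d{dt}E(u)=-\|u_t\|_2^2$ and
\[
\frac12\frac d{dt}\|u\|_2^2=\int_\Om uu_t=-2E(u)+\frac2N\|u\|_{2^*}^{2^*}\ge-2E(u)+c\|u\|_2^{2^*}.
\]
If $T=\infty$, then $\|u\|_2$ is bounded, since otherwise it would blow up in finite time. It follows that $E(u)\ge0$, since otherwise $\|u\|_2\to\infty$. Thus $\int_0^T\|u_t\|_2^2<\infty$ in all cases, and this bounds $\|u\|_2$ when $T<\infty$. The displayed identity and the upper bound on $E(u)$ give the first estimate in \eqref{H1}. The second follows from \eqref{Poh} with $X=\nu$ on $\pa\Om$.
\end{proof}

We now describe the setting of our local estimates. Let $q\in\bar\Om$, $0<r\le r_0$ and $t_0\ge3\tau_0$, with $B_r(q)\subset\Om$ if $q\in\Om$. We replace $u$ by
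\[
r^mu(q+rx,\,t_0+r^2t)
\]
and keep the name $u$. This function solves \eqref{P} in $\Om_r=(\Om-q)/r$ with $\la_r=\la r^2$ in place of $\la$, and we change $f$ and $F$ accordingly. Put $U=\Om_r\cap B_1$. Let $D$ be the integral of $\|u_t\|_2^2$ over the original interval $(t_0,T)$. It is invariant under the scaling.

Suppose that $0<d\le d_0$, $3\le T_*\le\infty$, $t_0+r^2(T_*+1)\le T$, and
\begin{equation}\label{S}
|u(x,t)|\le\ep_0|x|^{-m}\qquad\text{for }x\in\bar U,\ |x|\ge d,\ 0\le t\le T_*.
\end{equation}
Here $\ep_0=\ep_0(N)$, $r_0$ and $d_0$ are small constants, fixed in this order by finitely many requirements below. One of them is $\la r_0^2\le\ep_0^{p-1}$. Unless indicated, constants do not depend on $q,r,t_0,d,T_*$.

The \emph{background} $\bar u$ is the solution of $\bar u_t=\De\bar u+f(\bar u)$ in $U$ with $\bar u=u$ on $\pa U$, whose initial value is $u(\cdot,0)$ truncated at the levels $\pm\ep_0\max\{|x|,d\}^{-m}$. Put
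\[
v=u-\bar u,\qquad \si=\sup_{1\le t\le T_*}\|v(t)\|_2,\qquad M(t)=\|v(t)\|_p^p+\|v(t)\|_\kappa,
\]
where the norms are taken over $U$ and $\kappa$ is the conjugate exponent of $3N/5$. Note that $1<\kappa<p<2$. The main result of this section is the following estimate.

\begin{prop}\label{charge}
There is $\de=\de(N)>0$ such that, for $1\le t\le T_*$,
\[
\int_1^tM\,ds\le C\si^\de\int_1^t\|v\|_2^2\,ds+C\|v(1)\|_1 .
\]
\end{prop}

We first need pointwise bounds. Put $\al=m-\frac14>2$.

\begin{lem}\label{back}
The background exists on $[0,T_*]$, and
\begin{equation}\label{ubar}
|\bar u|\le3^{m/2}\ep_0\big(|x|^2+d^2+\min\{t,1\}\big)^{-m/2}.
\end{equation}
For $t\ge1$, the functions $\bar u(t)$ and $\bar u_t(t)$ are bounded in $C^2(\bar U\cap\bar B_{3/4})$, and
\begin{gather}
|v|\le Cd^\al|x|^{-m-\al}\ \ (|x|\ge d),\qquad |\na v|\le Cd^\al|x|^{-m-\al-1}\ \ (2d\le|x|\le\tfrac34),\label{neck}\\
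\|v(t)\|_2\le Cd,\qquad\|v(t)\|_1\le Cd^\al.\label{norms}
\end{gather}
\end{lem}

\begin{proof}
Let $s=|x|^2+d^2+\min\{t,1\}\le3$, and let $\Phi$ be the right side of \eqref{ubar}. Then
\[
(\pa_t-\De)\Phi\ge m(m-\tfrac12)\Phi/s\ge5\Phi/s,\qquad f(\Phi)\le6\ep_0^{p-1}\Phi/s .
\]
Also $|\bar u|\le\Phi$ on the parabolic boundary. The comparison principle gives the existence of $\bar u$ and \eqref{ubar}. Since $f'$ is H\"older continuous, Schauder estimates for $\bar u$, and then for $\bar u_t$, give the $C^2$ bounds.

The function $v$ vanishes on $\pa U$. By \eqref{S} and \eqref{ubar},
\begin{equation}\label{lin}
v_t=\De v+Vv,\qquad|V|\le C(N)\ep_0^{p-1}|x|^{-2}\qquad\text{for }|x|\ge d.
\end{equation}
Moreover, $v(\cdot,0)=0$ for $|x|\ge d$, and $|v|\le Cd^{-m}$ on $|x|=d$. Since $-\De|x|^{-m-\al}=(m^2-\al^2)|x|^{-m-\al-2}$, comparison gives the first bound in \eqref{neck}. Scaled gradient estimates give the second. Finally, $\int_{B_d}u^2\le Cd^2$ by \eqref{Morrey}. Together with \eqref{ubar} and \eqref{neck}, this gives \eqref{norms}.
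\end{proof}

\begin{proof}[Proof of Proposition \ref{charge}]
For $t\ge1$ and small $\ep_0$, we have $|f(u)-f(\bar u)|\le|v|+C|v|^p$. By Kato's inequality, $|v|$ is a subsolution of $(\pa_t-\De-1)|v|=C|v|^p$ in $B_1$. The first Dirichlet eigenvalue of $B_1$ is larger than $2$. Hence $e^{t(\De+1)}$ maps $L^1(B_1)$ to $L^\kappa(B_1)$ with norm at most $Ct^{-5/6}e^{-t}$, and Duhamel's formula yields
\[
\int_1^t\|v\|_\kappa\le C\|v(1)\|_1+C\int_1^t\|v\|_p^p .
\]
Splitting $U$ according to whether $|v|>L$, we get
\[
\|v\|_p^p\le L^{p-2}\|v\|_2^2+L^{p-\kappa}\|v\|_\kappa^\kappa\le L^{p-2}\|v\|_2^2+CL^{p-\kappa}\si^{\kappa-1}\|v\|_\kappa .
\]
Choose $L^{p-\kappa}=\si^{-(\kappa-1)/2}$. Since $\si\le Cd_0$ is small, the last term can be absorbed. Since $p<2$, we have $L^{p-2}=\si^\de$ with $\de>0$.
\end{proof}

The next lemma shows that $v$ is small whenever $u$ is close in $L^2$ to a small function.

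\begin{lem}\label{small}
Let $g=(|u|-\ep_0)_+$ in $U$. With $C_d$ depending on $d$, we have
\[
\|v(t)\|_1\le C_de^{-t}\|g(0)\|_1+C_d\int_0^te^{s-t}\big(\|g\|_1+\|g\|_p^p\big)ds
\]
and $\|v(t)\|_2^2\le C_d\|v(t)\|_1+\|g(t)\|_2^2$.
\end{lem}

\begin{proof}
Compare $u$ with its truncation at the level $\max\{\ep_0,\|\bar u(t)\|_\infty\}$. This gives $|f(u)-f(\bar u)|\le k(t)|v|+C_d(g+g^p)$, where $k\le C_d$, and $k\le1$ for $t\ge1$. Also $|v(0)|\le g(0)$. The first estimate now follows from Kato's inequality as above. The second follows from $|v|\le g+C_d$.
\end{proof}

\section{Estimates on safe regions}

We keep the setting of Section 2, and call $U\cap\{|x|\ge d\}$ the safe region. Fix $\chi\in C_0^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ in $B_{1/4}$. For $|x_0|\le2d$, put
\[
\phi=\chi\,|x-x_0|^2,\qquad d_1=d^{\al/(2\al-1/4)} .
\]
Then $4d\le d_1\le1/4$, $d_1^2\le d$, and $d_1^2=o(d)$ as $d\to0$. The purpose of this section is to prove the following result.

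\begin{prop}\label{safe}
For $2\le t\le T_*$, we have
\begin{gather}
\int_2^t\!\!\int_U\phi v_t^2\le Cd^2D+C\int_1^tM,\label{diss}\\
\int_2^t\!\!\int_{\pa\Om_r\cap\{d_1\le|x|\le\frac12\}}|x|^2|\na v|^2+\int_2^t\!\!\int_{\frac14\le|x|\le\frac12}|\na v|^2+\int_2^t\!\!\int_{|x|\ge\frac14}v^2\le C\int_1^tM.\label{flux}
\end{gather}
\end{prop}

The proof uses a weighted estimate for $u_t$.

\begin{lem}\label{Agmon}
For $1\le t\le T_*$, we have $\int_1^t\int_{B_{2d^{1/4}}}|x|^2u_t^2\le Cd^2D$.
\end{lem}

\begin{proof}
The function $z=u_t$ solves $z_t=\De z+f'(u)z$ and vanishes on $\pa\Om_r$. For small $\ep_0$, we have $|f'(u)|\le\frac14|x|^{-2}$ in the safe region. Let
\[
\psi=\eta\min\{|x|^2,\,d|x|^{-2}\},
\]
where $0\le\eta\le1$ is supported in $\{d\le|x|\le1\}$, equals $1$ for $2d\le|x|\le1/2$, and satisfies $|\na\eta|\le C/|x|$. Then $|\na\psi|\le2\psi/|x|+Cd$, so $|\na\psi|^2\le5\psi^2|x|^{-2}+Cd^2$. We have
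\[
\frac12\frac d{dt}\int\psi^2z^2+\int|\na(\psi z)|^2=\int\big(|\na\psi|^2+f'(u)\psi^2\big)z^2 .
\]
Hardy's inequality holds with the constant $m^2\ge25/4$. Therefore
\[
\frac12\frac d{dt}\int\psi^2z^2+\int\frac{\psi^2z^2}{|x|^2}\le Cd^2\int z^2 .
\]
Multiply by $\zeta^3$, where $\zeta=\min\{t,1\}$. Distinguishing whether $\zeta\ge3|x|^2$, we find
\[
\tfrac32\zeta^2\psi^2\le\tfrac12\zeta^3\psi^2|x|^{-2}+C\psi^2|x|^4,\qquad\text{and}\qquad\psi^2|x|^4\le d^2 .
\]
Integration in time gives $\int_1^t\int\psi^2|x|^{-2}z^2\le Cd^2D$. This proves the estimate on $2d\le|x|\le2d^{1/4}$. On $B_{2d}$ it is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{safe}]
Let $x\in\bar U$, $4d\le|x|\le1/2$, $s=|x|/8$ and $2\le t'\le t$. Write $P_s=(B_s(x)\cap U)\times(t'-s^2,t']$. The interior and boundary estimates for \eqref{lin} give
\begin{equation}\label{local}
s^{N+4}\sup_{P_s}|\na v|^2+s^4\int_{P_s}v_t^2\le C\int_{P_{2s}}v^2 .
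\end{equation}
Summing over a covering with bounded overlap, we bound the left side of \eqref{flux} by
\[
C\int_1^t\!\!\int_{|x|\ge d_1/2}|x|^{-1}v^2 .
\]
By \eqref{neck} and the definition of $d_1$, we have $|x|^{1/2}|v|\le C$ on this set. By H\"older's inequality, $\int|x|^{-3/2}|v|\le C\|v\|_\kappa$. This proves \eqref{flux}.

In the same way, \eqref{local} gives
\[
\int_2^t\!\!\int_{|x|\ge d^{1/4}}\phi v_t^2\le C\int_1^t\!\!\int_{|x|\ge d^{1/4}/2}|x|^{-2}v^2\le C\int_1^t\|v\|_1 ,
\]
because $|x|^{-2}|v|\le Cd^{(3\al-m-2)/4}\le C$ there.

It remains to treat the weight $\phi_1=\phi\,\chi(x/4d^{1/4})$. It is bounded in $C^2$, is supported in $B_{2d^{1/4}}$, and satisfies $\phi_1\le C(|x|^2+d^2)$. We have $v_t^2\le u_t^2-2\bar u_tv_t$. Since $v$ and $\phi_1\bar u_t$ vanish on $\pa U$, Lemma \ref{back} gives
\[
\Big|\int\phi_1\bar u_tv_t\Big|=\Big|\int v\,\De(\phi_1\bar u_t)+\int\phi_1\bar u_t\big(f(u)-f(\bar u)\big)\Big|\le CM .
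\]
Now \eqref{diss} follows from Lemma \ref{Agmon}.
\end{proof}

\section{Proof of main results}

We begin with the local Pohozaev identity, in the setting of Sections 2 and 3. Put
\[
H=F(\bar u+v)-F(\bar u)-f(\bar u)v\ge0,\qquad Q=f(\bar u+v)-f(\bar u)-f'(\bar u)v .
\]
As a function of $(\bar u,v)$, $H$ has the partial derivatives $Q$ and $H_v=f(u)-f(\bar u)$. Thus $v_t=\De v+H_v$. Since $f'$ is H\"older continuous with exponent $p-1$, we have $|Q|\le C|v|^p$. The function $H-\frac12\la_rv^2$ is homogeneous of degree $N/m$, so Euler's relation gives
\begin{equation}\label{Euler}
NH-mvH_v=\la_rv^2+m\bar uQ .
\end{equation}
Define the second moment
\[
R(t)=\int_U\phi\Big(\frac12|\na v|^2-H\Big)-m\int_U\chi v^2 .
\]

We call the center $x_0$ \emph{admissible} if $|x_0|\le2d$ and
\[
(x-x_0)\cdot\nu\le0\ \text{ on }\pa\Om_r\cap B_{d_1},\qquad(x-x_0)\cdot\nu\le|x|^2\ \text{ on }\pa\Om_r\cap B_1 .
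\]
If $q\in\pa\Om$ and $r_0$ is small, then $|x\cdot\nu|\le\frac12|x|^2$ and $\nu\cdot\nu(0)\ge\frac12$ on $\pa\Om_r\cap B_1$. Hence the choice
\begin{equation}\label{center}
x_0=0\ \text{ if }q\in\Om,\qquad x_0=d_1^2\,\nu(0)\ \text{ if }q\in\pa\Om
\end{equation}
is admissible, and it satisfies $|x_0|=o(d)$.

\begin{prop}\label{moment}
Let $x_0$ be admissible, $2\le t'\le3$ and $t'\le t''\le T_*$. Then
\[
R(t'')\ge R(t')+(2\la_r-C\si^\de)\int_{t'}^{t''}\|v\|_2^2\,dt-C\big(d^2D+\si^{2+\de}+\|v(1)\|_1\big).
\]
\end{prop}

\begin{proof}
Multiplying the equation of $v$ by $\phi v_t$, $\na\phi\cdot\na v$ and $\chi v$, we obtain
\begin{align*}
\frac d{dt}\int\phi\Big(\frac12|\na v|^2-H\Big)&=-\int\phi v_t^2-\int v_t\na\phi\cdot\na v-\int\phi Q\bar u_t,\\
-\int v_t\na\phi\cdot\na v&=\int\na^2\phi(\na v,\na v)-\int\Big(\frac12|\na v|^2-H\Big)\De\phi\\
&\qquad+\int Q\na\phi\cdot\na\bar u-\frac12\int_{\pa\Om_r}\pa_\nu\phi\,|\pa_\nu v|^2,\\
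-m\frac d{dt}\int\chi v^2&=2m\int\chi\big(|\na v|^2-vH_v\big)-m\int v^2\De\chi .
\end{align*}
We add these identities. In $B_{1/4}$ we have $\na^2\phi=2\,\mathrm{Id}$, so the terms with $|\na v|^2$ cancel, and the terms with $H$ and $H_v$ add up to twice the expression \eqref{Euler}. Outside $B_{1/4}$ we have $H+|vH_v|\le Cv^2$. All terms containing $Q$ are bounded by $CM$. Finally, on $\pa\Om_r$ we have $\pa_\nu\phi\le0$ for $|x|<d_1$, and $\pa_\nu\phi\le C|x|^2$ elsewhere. Proposition \ref{safe} therefore yields
\[
R(t'')-R(t')\ge2\la_r\int_{t'}^{t''}\|v\|_2^2-Cd^2D-C\int_1^{t''}M .
\]
We conclude by Proposition \ref{charge}, since $\int_1^{t'}\|v\|_2^2\le2\si^2$.
\end{proof}

The energy density has no sign. The next lemma shows that $R$ nevertheless measures the size of the cluster.

\begin{lem}\label{lower}
Fix $A\ge2$. Consider a sequence of choices of $(q,r,t_0,d,T_*)$ for which \eqref{S} holds, $d\to0$ and $D\to0$. Let $x_0$ be given by \eqref{center}. Suppose that there are points $x_1$ with
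\[
d/A\le|x_1|\le d,\qquad|x_1|^m|u(x_1,3)|\ge\ep_0 .
\]
Then, for all but finitely many terms, there is $t'\in[2,3]$ with $R(t')\ge c_1A^{-2}d^2$. The constant $c_1>0$ does not depend on $A$.
\end{lem}

\begin{proof}
Let $\ell=|x_1|$ and $J=[3-\ell^2,3]$. On $B_{\ell/2}(x_1)$ we have $|x-x_0|\ge\ell/4$, and $\bar u$, $\na\bar u$ are bounded. So Proposition \ref{conc}(ii) gives
\begin{equation}\label{low1}
\fint_J\int_{B_{2d}}\big(|x-x_0|^2|\na v|^2+v^2\big)\ge c\,\ell^2 .
\end{equation}
Fix $L\ge2$. By \eqref{neck}, and since $H\le C|x|^{-2}v^2$ in the safe region,
\begin{equation}\label{tail}
\int_{Ld\le|x|\le1/2}\big(|x|^2(|\na v|^2+H)+v^2\big)\le CL^{2-2\al}d^2 .
\end{equation}
Let $\eta=\chi(x/4Ld)$ and $\phi_L=\eta^2|x-x_0|^2$. Multiplying the equation of $v$ by $\phi_Lv$ gives
\[
\int\phi_LvH_v=\int\phi_L|\na v|^2-\frac12\int v^2\De\phi_L+\int\phi_Lvv_t .
\]
We combine this with \eqref{Euler}, \eqref{norms} and \eqref{tail}. Since $\De\phi_L/(2\cdot2^*)=m$ in $B_{Ld}$, the term $-m\int\chi v^2$ in $R$ is cancelled there, and
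\[
R=\frac1N\int\phi_L|\na v|^2-\frac1{2^*}\int\phi_Lvv_t+O(L^{2-2\al}d^2)+o(d^2).
\]
By \eqref{norms} and the bound on $\bar u_t$,
\[
\fint_J\Big|\int\phi_Lvv_t\Big|\le CL^2d^3\big(\ell^{-1}D^{1/2}+1\big)=o(d^2).
\]
Finally, apply the inequality $\int h^2\le\frac4{N^2}\int|x-x_0|^2|\na h|^2$ to $h=\eta v$. With \eqref{low1} and \eqref{tail}, this gives $\fint_J\int\phi_L|\na v|^2\ge c\,\ell^2-CL^{2-2\al}d^2$. The lemma follows by taking $L$ large in terms of $A$.
\end{proof}

When $T=\infty$, we also need the limit of $R$ at a fixed scale. We use the limit configurations $(w,\mu)$ of Proposition \ref{GC}.

\begin{lem}\label{limit}
Let $T=\infty$, and fix $q,r,d,x_0$. Take a sequence of initial times $t_0$ and of rescaled times $t\in[2,T_*]$ with $\|v(t)\|_2\to0$. Suppose that $t_0+r^2t\to\infty$ with limit configuration $(w,\mu)$. Then
\[
R(t)\to\int\phi\Big(\frac{x-q}r\Big)d\mu(x).
\]
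\end{lem}

\begin{proof}
We have
\[
\tfrac12|\na u|^2-F(u)=\big(\tfrac12|\na v|^2-H\big)+\big(\tfrac12|\na\bar u|^2-F(\bar u)\big)+\na\bar u\cdot\na v-f(\bar u)v .
\]
Multiply by $\phi$ and integrate. The last two terms tend to zero, after an integration by parts. The background converges to the rescaled $w$ in $L^2$, and hence in $C^1$ on the support of $\phi$. Proposition \ref{GC}(i) now gives the claim.
\end{proof}

We are ready to prove Theorem \ref{T1}.

\begin{proof}[Proof of Theorem \ref{T1}]
There are two cases.

\medskip
\noindent\emph{Case 1. $T=\infty$.}
Let $K=K(E(u(0)))$ be given by \eqref{DS}. If $\mu=0$ for all limit configurations, then the theorem follows from Proposition \ref{GC} and parabolic regularity. Suppose that this is not so. Among the limit configurations with the largest number of atoms, choose one with the largest number of atoms in $\Om$. Let $\mu=\sum_{i=1}^l\theta_i\de_{q_i}$ be its measure, and let $t_n$ be the corresponding times.

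\smallskip
\emph{Step 1: the concentration points do not move.} We claim that, for every $\eta>0$,
\begin{equation}\label{fixed}
|u(x,t)|\le K+1\qquad\text{if }\min_i|x-q_i|\ge\eta\text{ and $t$ is large}.
\end{equation}
Fix a small $r$ with $r^m(K+1)\le\ep_0$, such that the balls $B_r(q_i)$ are disjoint and lie in $\Om$ when $q_i\in\Om$. Let $\mathcal B=\bigcup_iB_{d_0r}(q_i)$. Let $s_n$ be the first time after $t_n$ at which $|u|\ge K+1$ somewhere in $\bar\Om\setminus\mathcal B$. By Proposition \ref{GC}(ii), $s_n-t_n\to\infty$. Since $r$ can be arbitrarily small, it suffices to prove that $s_n=\infty$ for large $n$.

Suppose that $s_n<\infty$ along a subsequence, with limit configuration $(w',\mu')$. The measure $\mu'$ is supported in $\overline{\mathcal B}$, since $u$ is bounded outside $\mathcal B$ on $[t_n,s_n]$. Condition \eqref{S} holds at each $q_i$, with $t_0=t_n$, $d=d_0$ and $T_*=(s_n-t_n)/r^2$. Clearly $D\to0$. All limit equilibria are bounded by $K$, so the function $g$ of Lemma \ref{small} tends to zero in $L^2$, uniformly in $t$. Hence $\si\to0$. As $\la_r>0$ is fixed, Proposition \ref{moment} and Lemma \ref{limit} give
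\begin{equation}\label{macro}
\int_{B_r(q_i)}|x-y|^2d\mu'(x)\ge\theta_i|q_i-y|^2
\end{equation}
whenever $|y-q_i|\le2d_0r$ and $(x-y)\cdot\nu\le0$ on $\pa\Om\cap B_r(q_i)$.

If $q_i\in\Om$, then every $y\in\bar B_{d_0r}(q_i)$ is allowed. If $q_i\in\pa\Om$, then $y=q'+C_0r^2\nu(q_i)$ is allowed for every $q'\in\pa\Om\cap\bar B_{d_0r}(q_i)$, where $C_0=C_0(\Om)$. Taking some $y\ne q_i$, we see that each $B_r(q_i)$ contains an atom $q_i'$ of $\mu'$. By the choice of $\mu$, there are no other atoms, and $q_i'\in\pa\Om$ whenever $q_i\in\pa\Om$.

If $q_i\in\Om$, the choice $y=q_i'$ in \eqref{macro} gives $q_i'=q_i$. If $q_i\in\pa\Om$, the choice $y=q_i'+C_0r^2\nu(q_i)$ gives $|q_i'-q_i|\le Cr^2<d_0r$. Thus $\mu'$ is supported in the open set $\mathcal B$, and $u(s_n)\to w'$ uniformly on $\bar\Om\setminus\mathcal B$. Since $|w'|\le K$, this contradicts the definition of $s_n$. So \eqref{fixed} holds.

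\smallskip
\emph{Step 2: a cluster cannot contract to a point.} Let $q=q_1$. Fix a small $r_1$ with $r_1^m(K+1)<\ep_0$, such that $\bar B_{r_1}(q)$ contains no other $q_i$. Define
\[
\rho(t)=\max\big\{|x-q|:\ |x-q|\le r_1,\ |x-q|^m|u(x,t)|\ge\ep_0\big\},
\]
with $\rho(t)=0$ if the set is empty. By \eqref{fixed}, $\rho(t)\to0$.

Suppose that $\rho(t)=0$ for all large $t$. Then \eqref{S} holds with $T_*=\infty$ for every $d$, and $\bar u=u$ if $d$ is small. By \eqref{ubar}, $u$ stays bounded near $q$. This is impossible, since $q$ is an atom.

Consequently, the times $\tau_j=\max\{t:\rho(t)\ge2^{-j}\}$ are defined for large $j$, are nondecreasing, and tend to infinity. Hence $\tau_j-\tau_{j-1}\ge j^{-2}$ for infinitely many $j$. For these $j$, take
\[
r=\frac1{2j},\qquad t_0=\tau_j-3r^2>\tau_{j-1},\qquad d=\frac{2^{1-j}}r,\qquad T_*=\infty,
\]
and choose $x_0$ by \eqref{center}. Then \eqref{S} holds, and Lemma \ref{lower} applies with $A=2$. By \eqref{norms}, $\si\le Cd$ is exponentially small in $j$, while $\la_r=\la/(4j^2)$. So $C\si^\de\le2\la_r$ for large $j$. Since $\al>2$ and $D\to0$, Proposition \ref{moment} and Lemma \ref{lower} give
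\begin{equation}\label{contra}
\inf_{t\ge3}R(t)\ge\frac{c_1}4d^2-o(d^2)\qquad\text{as }j\to\infty .
\end{equation}

Now fix $j$ and let $t\to\infty$. By Lemma \ref{small}, $\|v(t)\|_2\to0$. By \eqref{fixed}, $q$ is the only possible atom of a limit configuration in $B_r(q)$. Hence Lemma \ref{limit} gives $\limsup_{t\to\infty}R(t)\le C|x_0|^2$. Since $|x_0|=o(d)$, this contradicts \eqref{contra}. Case 1 is proved.

\medskip
\noindent\emph{Case 2. $T<\infty$.}
We show that this case does not occur. There are points $(x_n,t_n)\to(q,T)$ with $|u(x_n,t_n)|\to\infty$. Applying Proposition \ref{conc}(i) with $\beta=1$ at these points and passing to the limit, we get
\begin{equation}\label{dens}
\E_{q,T}(\tau)\ge c-C\tau^{1/4},\qquad0<\tau\le\tau_0 .
\end{equation}

\smallskip
\emph{Step 1: existence of a safe region.} Let $u_r(x,t)=r^mu(q+rx,T+r^2t)$. We claim that, for $0<\eta<L$,
\begin{equation}\label{ann}
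\int_{-2}^{-1}\!\!\int_{\eta\le|x|\le L}\big(|\na u_r|^2+u_r^2\big)\to0\qquad\text{as }r\to0 .
\end{equation}
By Lemma \ref{energy} and Proposition \ref{mono}(i), both $\pa_tu_r$ and $x\cdot\na u_r+mu_r$ tend to zero in $L^2_{\rm loc}(\R^N\times[-2,-1])$. By \eqref{Morrey}, $u_r$ is precompact in this space. Any limit is homogeneous of degree $-m$ in $x$ and has a locally square integrable gradient, so it is zero. Thus $u_r\to0$ and $x\cdot\na u_r\to0$ in $L^2_{\rm loc}$.

Testing the equation with $\psi u_r$ shows that $\iint\psi(|\na u_r|^2-|u_r|^{2^*})\to0$ for every $\psi\in C_0^\infty(\R^N)$. Now use \eqref{Poh} with $X=\psi(|x|)x$, where $\psi$ is nonincreasing, compactly supported and constant near $0$. The boundary term is absent if $q\in\Om$. If $q\in\pa\Om$, then $|x\cdot\nu|\le Cr|x|^2$, and by \eqref{H1} the time integral of the boundary term is at most
\[
C\int_{T-2r^2}^T\int_{\pa\Om}|\pa_\nu u|^2\le Cr^{1/2}.
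\]
What remains is $\iint|x|\psi'(|x|)|\na u_r|^2\to0$. This proves \eqref{ann}.

Define $\rho(t)$ as in Case 1, with $\sqrt{T-t}$ in place of $r_1$. By \eqref{ann} and Proposition \ref{conc}(ii), $\rho(t)=o(\sqrt{T-t})$. Suppose that $\rho(t)=0$ for all $t$ near $T$. As in Case 1, Lemma \ref{back} then bounds $u_r$ and $\na u_r$ on $B_{1/2}\times[-2,-1]$. Together with \eqref{ann} and \eqref{Morrey}, this gives
\[
\limsup_{r\to0}\int_1^2\E_{q,T}(r^2\tau)\,d\tau\le0,
\]
which contradicts \eqref{dens}.

\smallskip
\emph{Step 2: choice of the times.} Let $A\ge2$ be a large number, to be fixed below. Put $\tau_j=\max\{t:\rho(t)\ge A^{-j}\}$ and $b_j=T-\tau_j$. By Step 1, $b_j\to0$ and $A^{2j}b_j\to\infty$. We claim that there are $\omega>0$, infinitely many $j$, and numbers $h_j$ such that
\begin{equation}\label{select}
A^{2j}h_j\to\infty,\qquad\tau_j-\tau_{j-1}\ge\omega h_j,\qquad\tau_{j+1}-\tau_j\le h_j,\qquad b_{j+1}\ge\omega h_j .
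\end{equation}
Let $\gamma_j=\log(b_j/b_{j+1})\ge0$. Then $\sum\gamma_j=\infty$ and $\liminf\gamma_j\le2\log A$.

Suppose first that $\gamma_i\ge\eta$ for infinitely many $i$, where $0<\eta<1$. For each such $i$, let $j>i$ be the first index with $\gamma_j\le3\log A$. Then $\gamma_{j-1}\ge\eta$, and $h_j=b_j$ satisfies \eqref{select}.

Suppose next that $\gamma_j\to0$, so that $b_j=e^{-o(j)}$. There are infinitely many $i$ with $\gamma_i\ge i^{-2}$. For each of them, let $j-1$ maximize $\gamma$ over the indices not smaller than $i$. Then $\gamma_{j-1}\ge\max\{\gamma_j,j^{-2}\}$, and $h_j=\gamma_{j-1}b_j$ satisfies \eqref{select}.

\smallskip
\emph{Step 3: conclusion.} For $j$ as in \eqref{select}, take
\[
r^2=\frac{\omega h_j}5,\quad t_0=\tau_j-3r^2,\quad d=\frac{A^{1-j}}r,\quad t_*=\frac{\tau_{j+1}-t_0}{r^2},\quad T_*=t_*+3,
\]
and choose $x_0$ by \eqref{center}. Then \eqref{S} holds, $d\to0$, $D\to0$ and $T_*\le6+5/\omega$. Since $T_*$ is bounded, Proposition \ref{moment}, \eqref{norms} and Lemma \ref{lower} give
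\begin{equation}\label{contra2}
R(t)\ge c_1A^{-2}d^2-o(d^2)\qquad\text{for }3\le t\le T_* .
\end{equation}

On $[t_*,T_*]$, condition \eqref{S} holds with $d'=d/A^2$ in place of $d$. Let $\tilde v$ be the corresponding remainder, formed with the background that starts at time $t_*$. On $[T_*-1,T_*]$, the difference $\na v-\na\tilde v$ is bounded in $B_{3/4}$. Since $H\ge0$, \eqref{tail} gives
\[
R\le\int_{B_{Ld}}|x-x_0|^2|\na\tilde v|^2+C(Ld)^{N+2}+CL^{2-2\al}d^2 .
\]
By \eqref{neck} for $\tilde v$ and by \eqref{Morrey}, the average of the first term over $[T_*-1,T_*]$ is at most $Cd'^2=CA^{-4}d^2$, with $C$ independent of $A$ and $L$. Divide by $d^2$, and let $j\to\infty$ and then $L\to\infty$. By \eqref{contra2}, we obtain $c_1A^{-2}\le CA^{-4}$. This is false for large $A$, and the proof is complete.
\end{proof}

We turn to Theorem \ref{T2}.

\begin{proof}[Proof of Theorem \ref{T2}]
(i) Suppose that $u_n$ are global solutions with $\|u_n(0)\|_\infty\le B$ and $\|u_n(t_n)\|_\infty\to\infty$. After a fixed small shift in time, $u_n(0)$ is bounded in $C^1(\bar\Om)$. So $0\le E(u_n(t))\le B'$ for some $B'$, by Lemma \ref{energy}. Choose $K\ge K(B')$ with $\|u_n(0)\|_\infty\le K$. Let $s_n$ be the last time before $t_n$ at which $\|u_n\|_\infty=K+1$.

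There is $\tau>0$ such that $u_n$ is uniformly bounded on $[s_n,s_n+\tau]$. Along a subsequence, $u_n(s_n+\tau)$ converges in $C^1(\bar\Om)$. Let $u$ be the solution which starts from the limit. By continuous dependence, $0\le E(u(t))\le B'$ as long as $u$ exists. By Theorem \ref{T1} and \eqref{DS}, $u$ is global and bounded, and $\|u(t)\|_\infty<K+1$ for some $t$. Hence $u_n$ is uniformly bounded on $[s_n,s_n+\tau+t]$, and $\|u_n(s_n+\tau+t)\|_\infty<K+1$ for large $n$. The first fact gives $s_n+\tau+t<t_n$. The second then contradicts the choice of $s_n$.

(ii) We use a well-known dynamical argument; compare \cite{QS}. Let $\Om$ be a ball and $3\le N\le6$. For small $\la>0$, problem \eqref{BN} has no sign-changing radial solution. See \cite{BN} for $N=3$, and \cite{ABP} for $N=4,5,6$. Take such a $\la<\la_1(\Om)$, so that the equilibrium $0$ is asymptotically stable.

Let $\Pi$ be a two-dimensional space of radial functions in $C_0^\infty(\Om)$. Let $\mathcal O\subset\Pi$ be the set of initial values whose solutions are global and tend to $0$. It is an open symmetric neighborhood of $0$. It is bounded, since $E\ge0$ on $\mathcal O$.

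Suppose that the a priori estimate holds. Then every $u_0\in\pa\mathcal O$ has a global bounded solution. Along a sequence of times, it converges in $C^1(\bar\Om)$ to a radial equilibrium. This equilibrium is not zero, because $u_0\notin\mathcal O$, and it does not change sign. By Hopf's lemma and the maximum principle, the solution is eventually positive or eventually negative. The sign is an odd and locally constant function of $u_0\in\pa\mathcal O$. This contradicts the Borsuk--Ulam theorem.
\end{proof}

\appendix

\section{A monotonicity formula}

The results of this appendix adapt the method of Giga and Kohn \cite{GK}. Similar regularity criteria can be found in \cite{CDZ,WW}. We include the proofs because $\Om$ is not convex.

Let $a\in\bar\Om$, let $\bar t\in[2\tau_0,T]$ be finite, and let $0<\tau\le2\tau_0$. With $u$ evaluated at time $\bar t-\tau$, put
\begin{gather*}
G=e^{-|x-a|^2/4\tau},\qquad W=u_t-\frac{(x-a)\cdot\na u+mu}{2\tau},\\
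\E_{a,\bar t}(\tau)=\int_\Om\Big(e(u)+\frac m{4\tau}u^2\Big)G,\qquad I(\tau)=\frac1\tau\int_\Om u^2G .
\end{gather*}

\begin{prop}\label{mono}
\textup{(i)} For $0<\tau_1\le\tau_2\le\tau_0$, we have $|\E(\tau_1)|\le C$ and
\[
\E(\tau_1)+\frac12\int_{\tau_1}^{\tau_2}\!\!\int_\Om W^2G\le\E(\tau_2)+C\tau_2^{1/4}.
\]
\textup{(ii)} If $B>0$ and $\E\le B$ on $(0,\tau]$, then $I(\tau)\le CB^{2/2^*}$.

\noindent\textup{(iii)} If $t\ge2\tau_0$, $2s^2\le\tau_0$ and $t+2s^2\le T$, then
\begin{equation}\label{Morrey}
\int_{B_s(a)}u(t)^2+\int_t^{t+s^2}\!\!\int_{B_s(a)}\big(|\na u|^2+|u|^{2^*}\big)\le Cs^2 .
\end{equation}
\end{prop}

\begin{proof}
Written in the original variables, and with the linear term included, the identities of \cite{GK} read
\begin{align}
-\E'(\tau)&=-\int_\Om W^2G+\la\int_\Om uWG-\frac1{4\tau}\int_{\pa\Om}(x-a)\cdot\nu\,|\pa_\nu u|^2G,\label{GK1}\\
-\frac\tau2I'(\tau)&=-2\E+\frac2N\int_\Om|u|^{2^*}G+\la\tau I\ge-2\E+cI^{2^*/2}.\label{GK2}
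\end{align}
On $\pa\Om$ we have $-(x-a)\cdot\nu\le C|x-a|^2$. Also $|x-a|^2G\le C\tau$. By Lemma \ref{energy}, the right side of \eqref{GK1} is therefore at most
\[
-\frac12\int_\Om W^2G+C\big(1+\|u_t\|_2^{3/2}\big).
\]
H\"older's inequality in time gives the displayed inequality in (i), for all $\tau_2\le2\tau_0$. Choosing $\tau_2\in[\tau_0,2\tau_0]$ with $\|u_t(\bar t-\tau_2)\|_2\le C$ and using \eqref{H1}, we get $\E\le C$ on $(0,\tau_0]$.

If (ii) were false, then by \eqref{GK2} the function $I$ would blow up at a finite value of $-\log\tau$. So (ii) holds, and $I\le C$. If $\E(\tau_1)$ were very negative, then $\E\le-1$ on $(0,\tau_1]$, and \eqref{GK2} would make $I$ unbounded. This completes (i). For (iii), take $\bar t=t+2s^2$, integrate \eqref{GK2} over $[s^2,2s^2]$, and use the bounds on $I$ and $\E$.
\end{proof}

\begin{prop}\label{conc}
Let $x_1\in\Om$ and $3\tau_0\le t_1<T$.

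\noindent\textup{(i)} Suppose that $|u(x_1,t_1)|\ge\beta s^{-m}$, where $0<\beta\le1$ and $s^2\le\tau_0$. Then there is $(a,\bar t)$ with $|a-x_1|\le s$ and $t_1-s^2\le\bar t\le t_1$ such that
\[
\E_{a,\bar t}(\tau)\ge c\beta^{2^*}-C\tau^{1/4}\qquad\text{for }s^2\le\tau\le\tau_0 .
\]
\textup{(ii)} For every $\ep\in(0,1]$ there are $c_\ep,\ell_\ep>0$ such that, if $\ell\le\ell_\ep$ and $|u(x_1,t_1)|\ge\ep\ell^{-m}$, then
\[
\fint_{t_1-\ell^2}^{t_1}\int_{B_{\ell/2}(x_1)}\big(|\na u|^2+\ell^{-2}u^2\big)\ge c_\ep .
\]
\end{prop}

\begin{proof}
(i) Let $k(x,t)=s-\max\{|x-x_1|,|t-t_1|^{1/2}\}$. Let $(a,\bar t)$ maximize $k^m|u|$ over $\{k\ge0,\ t\le t_1\}$. Put $Z=|u(a,\bar t)|$ and $s_1=\min\{k(a,\bar t)/2,Z^{-1/m}\}$. Then $Zs_1^m\ge2^{-m}\beta$. On the backward cylinder of radius $s_1$ at $(a,\bar t)$, we have $|u|\le2^mZ$ and $|f(u)|\le Cs_1^{-2}Z$. By the H\"older estimates up to the boundary, $|u|\ge Z/2$ on the backward cylinder of radius $cs_1$. Hence $I(c^2s_1^2)\ge c\beta^2$. Now apply Proposition \ref{mono}(ii), and then Proposition \ref{mono}(i).

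(ii) Apply (i) with $s=\vartheta\ell$ and $\beta=\ep\vartheta^m$, where $\vartheta\le1/8$. The average of $\E_{a,\bar t}$ over $[s^2,2s^2]$ is then at least $c\,\ep^{2^*}\vartheta^N-C\ell^{1/2}$. Cover $\Om\setminus B_{\ell/4}(a)$ by balls of radius comparable to $s$. By \eqref{Morrey}, this set contributes at most $Ce^{-c/\vartheta^2}$ to the average. It remains to fix $\vartheta$ small, and then $\ell_\ep$ small.
\end{proof}

\section{Global compactness result}

\begin{prop}\label{GC}
Let $T=\infty$ and $t_n\to\infty$. After passing to a subsequence, there are a solution $w$ of \eqref{BN} and a measure $\mu=\sum_{i=1}^l\theta_i\de_{q_i}$ on $\bar\Om$, with $l\ge0$,
\[
\theta_i\ge\theta_0(N)>0\qquad\text{and}\qquad E(w)+\sum_i\theta_i\le E(u(0)),
\]
such that the following hold uniformly for $t$ in bounded intervals.

\noindent\textup{(i)} $u(t_n+t)\to w$ in $L^2(\Om)$, and for every $\psi\in C^1(\bar\Om)$,
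\[
\int_\Om\psi\,e(u(t_n+t))\to\int_\Om\psi\,e(w)+\int\psi\,d\mu .
\]
\textup{(ii)} $u(t_n+t)\to w$ uniformly on compact subsets of $\bar\Om\setminus\{q_1,\dots,q_l\}$.
\end{prop}

We call $(w,\mu)$ a \emph{limit configuration}. Since $E(w)\ge0$, the number of atoms is bounded. By \eqref{DS}, $|w|\le K(E(u(0)))$.

\begin{proof}
Choose $s_n\in[t_n,t_n+1]$ with $\|u_t(s_n)\|_2\to0$. By \eqref{H1}, $u(s_n)$ is a bounded Palais--Smale sequence. Its weak limit $w$ solves \eqref{BN}, and is a classical solution by \cite{BK}. For $\psi\in C^2(\bar\Om)$, we have
\begin{equation}\label{Neh}
\int_\Om\psi\big(|\na u|^2-|u|^{2^*}\big)=\int_\Om\Big(\frac12\De\psi+\la\psi\Big)u^2-\int_\Om\psi uu_t .
\end{equation}
Hence $|\na u(s_n)|^2$ and $|u(s_n)|^{2^*}$ have the same defect measure, which we denote by $N\mu$. By the concentration-compactness lemma \cite{Li}, $N\mu$ is a sum of atoms of mass at least $S^{N/2}$, where $S$ is the Sobolev constant. This gives (i) at the times $s_n$, and the energy inequality. Next,
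\[
\frac d{dt}\int_\Om\psi\Big(e(u)-\frac\la2u^2\Big)=-\int_\Om\psi u_t^2-\int_\Om u_t\na u\cdot\na\psi .
\]
By Lemma \ref{energy}, the right side and $\|u_t\|_2$ tend to zero in $L^1$ on bounded time intervals around $t_n$. This proves (i).

By (i) and \eqref{Neh}, the measures $|\na u(t_n+t)|^2dx\,dt$ converge weakly to $(|\na w|^2dx+N\mu)\,dt$. Let $x_1$ be away from the atoms, and let $\ell$ be small. Then the average in Proposition \ref{conc}(ii) is at most $C\ell^{N-2}+o(1)$ as $n\to\infty$. So $u(t_n+t)$ is locally bounded away from the atoms, and (ii) follows from the H\"older estimates.
\end{proof}

\end{document}
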